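\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\im}{\operatorname{im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[The constant in the Boston--Shalev conjecture]{The sharp asymptotic constant in the Boston--Shalev conjecture, and a bound without exceptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fulman and Guralnick proved that, with finitely many exceptions, the proportion of derangements in a finite simple transitive group is at least $.016$. We show that $.016$ can be replaced by any number less than $\prod_{i\ge1}(1-2^{-i})=.288788\ldots$, and by no other. In particular, the value $2/7$ proposed by Boston et al.\ fails only finitely often. More precisely, for primitive actions the proportions have exactly four limit points below $1/3$, each coming from one family of groups. We also show that the proportion is at least $1/20$ with no exceptions.
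\end{abstract}

\maketitle

\section{Introduction}

Let a finite group $G$ act transitively on a set of size $N>1$, and let $\delta(G)$ be the proportion of derangements, that is, of elements without fixed points. Jordan showed that $\delta(G)>0$, and Cameron and Cohen \cite{CC} that $\delta(G)\ge 1/N$. Boston et al.\ \cite{BDF} and Shalev conjectured that $\delta(G)$ is bounded away from $0$ for (nonabelian) simple $G$. This was proved for alternating groups by {\L}uczak and Pyber \cite{LP}, and in general by Fulman and Guralnick \cite{FG1,FG2,FG3,FG4}. The main theorem of \cite{FG4} gives $\delta(G)\ge .016$ with finitely many exceptions. See \cite{EG} for another proof of the conjecture.

The best constant has remained unknown. The value $2/7$ was suggested in \cite{BDF}, but Burness found an action of ${}^2F_4(2)'$ with $\delta=89/325$. Burness and Fusari \cite{BF} proved $\delta(G)\ge 89/325$ for sporadic groups and for primitive groups with soluble point stabilizers, and speculated that it always holds. See \cite[Question 2.24]{Ha}, and \cite[Conjecture 2.25]{Ha} for the asymptotic problem. Put
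\[ \kappa_q=\prod_{i\ge1}(1-q^{-i}),\qquad c_q=\prod_{i\ge1}(1-q^{1-2i}). \]
By work of Neumann and Praeger \cite{NP}, the proportion for $SL(n,2)$ on $1$-spaces tends to $\kappa_2$. We show that no family does worse.

\begin{thm}\label{main}
Let $c<\kappa_2=.288788\ldots$. Then $\delta(G)>c$ for all but finitely many finite simple transitive groups $G$. Infinitely many such groups have $\delta(G)<\kappa_2$.
\end{thm}

Thus the bound $2/7=.2857\ldots$ holds with finitely many exceptions. Theorem \ref{main} follows from a more precise result.

\begin{thm}\label{four}
Let $\varepsilon>0$. All but finitely many finite simple primitive groups $G$ with $\delta(G)\le 1/3-\varepsilon$ belong to the four families below. In each family, $\delta(G)$ has the stated limit.
\[
\begin{array}{|l|l|l|}\hline
G&\text{action}&\text{limit}\\ \hline
PSL(n,2)&\text{$1$-spaces or hyperplanes}&\kappa_2=.2887\ldots\\
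PSL(n,3)&\text{$1$-spaces or hyperplanes}&\kappa_3^2=.3137\ldots\\
Sp(2m,2)&\text{quadratic forms of one type}&\frac{c_2}{2}\sum_{d\ge0}\frac{2^{-d}}{|GL(d,2)|}=.3234\ldots\\
PSL(n,4)&\text{$1$-spaces or hyperplanes}&\kappa_4^3=.3264\ldots\\ \hline
\end{array}
\]
\end{thm}

The number $1/3$ is also sharp: it is the limit for $PSL(3,q)$ on $1$-spaces as $q\to\infty$.

As far as we know, no numerical bound has been proved for all simple groups. In the introduction to \cite{FG1} it was thought likely that a constant of about $1/25$ admits no exceptions. We confirm this.

\begin{thm}\label{all}
Every finite simple transitive group satisfies $\delta(G)\ge 1/20$.
\end{thm}

We do not prove the bound $89/325$ for all $G$. By Theorem \ref{main}, it has at most finitely many counterexamples.

Section \ref{back} collects background. Section \ref{weyl} proves two results on Weyl groups and settles bounded rank. The passage to Weyl groups there, like the reduction to subspace actions in large rank, is due to Fulman and Guralnick.

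Section \ref{large} treats large rank. The bound $.016$ counts only regular semisimple derangements, and over small fields we must count the others too. For linear groups and totally singular subspaces we use Harris's correlation inequality. For nondegenerate subspaces we show that an element with one fixed point often has a second.

Section \ref{explicit} contains the estimates for Theorem \ref{all}, and Section \ref{proofs} deduces the three theorems. All three depend on the classification of finite simple groups.

\section{Background}\label{back}

\subsection{Earlier results}

We use the following theorems.

\begin{thm}[Fulman--Guralnick]\label{FG} \
\begin{enumerate}
\item {\rm\cite[\S3]{FG1}} Let $X$ be a simply connected simple algebraic group of fixed type, and $F$ a Steinberg endomorphism with field parameter $q$. Consider the maximal subgroups of $X^F$ not of the form $Y^F$, with $Y$ a proper closed $F$-stable subgroup of maximal rank. The proportion of elements lying in their union tends to $0$ as $q\to\infty$.
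\item {\rm\cite{FG4,FG5}} In a classical group of dimension $n$, the proportion of elements lying in a proper irreducible subgroup tends to $0$ as $n\to\infty$, uniformly in $q$. Here the orthogonal subgroups of $Sp(n,q)$, $q$ even, are excluded.
\item {\rm\cite{FG3}, \cite[\S2]{FG4}} In a classical group of dimension $n$, the proportion of elements fixing a totally singular or nondegenerate $k$-space, $k\le n/2$, is $O(k^{-.005})$. For linear groups all subspaces count as totally singular.
\end{enumerate}
\end{thm}

\begin{thm}[Burness--Fusari \cite{BF}]\label{BFthm}
The minimum of $\delta(A_n)$ over all transitive actions tends to $1/e$. If $G$ is simple and primitive, and either $G$ is sporadic or the point stabilizer is soluble, then $\delta(G)\ge 89/325$.
\end{thm}

\subsection{Fixed points}

\begin{lemma}\label{fp}
Let $G$ be transitive with point stabilizer $H$.
\begin{enumerate}
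\item $\delta(G)$ is at least half the proportion of $h\in H$ with $\fix(h)\ge2$.
\item Let $A\subseteq G$. Suppose that each $g\in A$ centralizes a subgroup all of whose orbits have length at least $b$. Then $\delta(G)\ge(1-1/b)|A|/|G|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Count pairs consisting of an element $g$ and a fixed point, with weight $1/\fix(g)$. This shows that $1-\delta$ is the average of $1/\fix(h)$ over $H$, giving (1).

The average of $\fix(g)$ over $G$ is $1$, so $\delta$ is the average of $\max(\fix(g)-1,0)$. Each $g\in A$ fixes no point or at least $b$ points. Hence $\delta\ge(b-1)(|A|/|G|-\delta)$, which is (2).
\end{proof}

\subsection{Maximal tori}\label{tori}

Let $X$ be connected reductive with Weyl group $W$ and Steinberg endomorphism $F$. Let $\sigma$ be the map of finite order induced by $F$ on the reflection representation. The classes of $F$-stable maximal tori $T_w$ correspond to the $W$-classes of elements $w\in W\sigma$; see \cite{Ca}. The next lemma is well known \cite{Le,IKS,NiP}.

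\begin{lemma}\label{model}
Choose uniformly, in turn, $w\in W\sigma$, $s\in T_w^F$, and a unipotent $u\in C_{X^F}(s)$. Then the class of $su$ is distributed as the class of a uniform element of $X^F$.
\end{lemma}

\begin{proof}
By Steinberg's theorems for $C_X(s)^\circ$, the number of choices of $u$ equals the number of $F$-stable maximal tori containing $s$. So the semisimple part of a uniform element is distributed as $s$ in a uniform pair $(T,s)$ with $s\in T^F$. There are $|X^F|/|C_W(w)|$ pairs with $T$ of type $w$.
\end{proof}

We fix notation for classical groups. Let $\Gamma$ be $GL(n,q)$, $U(n,q)$, $Sp(n,q)$ or $SO^\epsilon(n,q)$, with natural module $V$ over $\F$. Thus $\F=\F_{q^2}$ in the unitary case and $\F=\F_q$ otherwise. For orthogonal groups with $q$ even, $n$ is even and $SO$ means $\Omega$. Let $\theta$ be the determinant for $GL$ and $U$, the spinor norm for $SO$ with $q$ odd, and trivial otherwise. Put $S=\ker\theta$, so that the simple group is $S/Z(S)$. Put $m=n$ for $GL$ and $U$, and $m=\lfloor n/2\rfloor$ otherwise.

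Lemma \ref{model} now reads as follows. Choose a uniform $\pi\in S_m$. For $Sp$ and $SO$ give its cycles independent uniform signs, conditioned to have product $\epsilon$ in the case of $SO^\epsilon(2m,q)$. For each cycle $c$, of length $j$, choose a uniform element $x_c$ of a cyclic group $A_c$ of roots of unity. Then $s$ acts on a summand $V_c$ as follows.
\[
\begin{array}{|l|l|l|}\hline
&|A_c|&\text{eigenvalues }(0\le i<j)\\ \hline
GL&q^j-1&x_c^{q^i}\\
U&q^j-(-1)^j&x_c^{(-q)^i}\\
Sp,\ SO,\text{ sign }\pm&q^j\mp1&x_c^{q^i},\ x_c^{-q^i}\\ \hline
\end{array}
\]
For $SO(2m+1,q)$ there is also a fixed line $V_0$, and the type of $V_0^\perp$ is the product of the signs. The map $\theta$ sends each $A_c$ onto $\theta(\Gamma)$. A uniform element of $S$ is obtained by conditioning on $\prod\theta(x_c)=1$, which does not change the distribution of $\pi$ and the signs.

\subsection{Characteristic polynomials}\label{poly}

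Let $\Gamma$ be $GL$, $U$ or $Sp$, and write $\phi^*$ for the (conjugate) reciprocal of a monic polynomial $\phi$. The centralizer of a semisimple element has one direct factor for each irreducible $\phi$, or for each set $\{\phi,\phi^*\}$ if $\Gamma\ne GL$. Put $Q=|\F|^{\deg\phi}$ and $R=Q^{1/2}$. The factor is $GL(a,Q)$ if $\Gamma=GL$ or $\phi\neq\phi^*$. It is $Sp(2a,q)$ if $\Gamma=Sp$ and $\phi=z\pm1$, and $U(a,R)$ otherwise. The multiplicity $m_\phi$ of $\phi$ is respectively $a$, $2a$, $a$, and the proportion of unipotent elements in the factor is respectively
\begin{equation}\label{wts}
\frac{Q^{-a}}{\prod_{i=1}^a(1-Q^{-i})},\qquad \frac{q^{-a}}{\prod_{i=1}^a(1-q^{-2i})},\qquad \frac{R^{-a}}{\prod_{i=1}^a(1-(-R)^{-i})}.
\end{equation}
The proportion of elements of $\Gamma$ with a given characteristic polynomial is the product of these numbers.

We need two standard consequences \cite{F,NP}. First, as $n\to\infty$ the $m_\phi$ become independent, with distributions proportional to \eqref{wts}. The probabilities of $m_\phi=0$ are $\kappa_Q$, $c_q$ and $\prod_{i\ge1}(1+(-R)^{-i})$. Second, the proportion $s_m(q)$ of elements of $Sp(2m,q)$ with no eigenvalue $\pm1$ satisfies
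\begin{equation}\label{sm}
\sum_{m\ge0}s_m(q)t^m=\frac1{1-t}\prod_{i\ge1}(1-tq^{1-2i})^{\gcd(2,q-1)}.
\end{equation}
Numerically, $c_2=.4194\ldots$, $c_q\ge1-q/(q^2-1)$ and $\kappa_q\ge1-q^{-1}-q^{-2}$.

\begin{lemma}\label{block}
Let $h\in O^\pm(2a,2)$ be a single unipotent Jordan block. Its nonzero fixed vector is nonsingular if and only if $a=1$.
\end{lemma}

\begin{proof}
Write the fixed vector as $u=(h-1)v$. The quadratic form takes the value $(u,v)$ at $u$. This vanishes exactly when $v\in u^\perp=\im(h-1)$, that is, when $a>1$.
\end{proof}

\section{Weyl groups and bounded rank}\label{weyl}

The first lemma adapts an induction of Dixon \cite{D}.

\begin{lemma}\label{dixon}
Let $1\le k\le K$ and $m\ge k+K$. For $j>K$ let $0\le\eta_j\le\eta\le1$, with $\sum\eta_j\le E$. From a uniform $\pi\in S_m$ discard all cycles of length at most $K$, and discard each cycle of length $j>K$ independently with probability $\eta_j$. The probability that fewer than $k$ points are discarded is at least
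\[ \gamma=\frac{k(1-\eta)}{k+2K+E}. \]
\end{lemma}

\begin{proof}
Call the probability $\rho_m$, for any $m\ge0$; it is $1$ for $m<k$. Considering the cycle through a given point gives
\[ m\rho_m\ge\sum_{j=K+1}^m(1-\eta_j)\rho_{m-j}. \]
The terms with $j>m-k$ contribute at least $k(1-\eta)$. By induction, those with $j\le m-k-K$ contribute at least $\gamma(m-k-2K-E)$. The total is $\gamma m$.
\end{proof}

With $K=k$ and $\eta=E=0$ this is Dixon's theorem: at most $2/3$ of the elements of $S_m$ fix a $k$-set, for $0<k<m$. We extend it to all Weyl groups.

\begin{prop}\label{twothirds}
Let $W$ and $\sigma$ come from a simple algebraic group. Let $W_0$ be a proper reflection subgroup of $W$, normalized by $x\in W\sigma$. Then at most $2/3$ of the elements of $W\sigma$ are $W$-conjugate into $W_0x$.
\end{prop}

\begin{proof}
If an element of $W\setminus W_0$ normalizes the set $W_0x$, then this set has at most $|W:W_0|/2$ conjugates, and they cover at most half of $W\sigma$. This allows two reductions. If $W\sigma=\pm W$, we may assume that $x\in W$, then that $x\in W_0$, and then that $W_0$ is a self-normalizing maximal reflection subgroup. If $-1\in W$, we may assume that $-1\in W_0$. For the reflection subgroups of $W$ see \cite{DL}.

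\emph{Classical types.} Type $A$ is Dixon's theorem. In types $B_m$, $C_m$, $D_m$, ${}^2D_m$, the coset $W\sigma$ projects uniformly onto $S_m$. By type $A$ we may assume that $W_0$ maps onto $S_m$. In types $B$ and $C$, $W_0$ then lies in the normal subgroup $W(D_m)$ of index $2$. Otherwise $m\ge4$, and $W_0x$ is conjugate in $W(B_m)$ to $S_m$ or $-S_m$. The signed permutations with all cycles positive form a proportion $\binom{2m}{m}4^{-m}\le35/128$ of $W(B_m)$. So at most $35/64$ of the coset is covered.

\emph{Types $G_2$, ${}^2G_2$, ${}^3D_4$, $F_4$.} Since $-1\in W_0$, its type is $A_1\tilde A_1$ in the first two cases, $A_1^4$ in the third, and $B_4$ or $C_4$ in the last. In each case $W_0$ has three conjugates, on which $W$ induces $S_3$. One third of the elements of $W\sigma$ normalize none of them.

\emph{Types ${}^2B_2$, ${}^2F_4$.} Here $W_0\ne1$ contains reflections in roots of both lengths. For ${}^2B_2$ this is impossible. For ${}^2F_4$, the group $W_0$ lies in a subgroup of type $B_4$ or $C_4$, hence in one of each type. A short reflection lies in just one of the three subgroups of type $B_4$. So the one containing $W_0$ is normalized by $y^2$ for all $y\in W_0x$. Now $W$ induces $S_3\times S_3$ on the subgroups of types $B_4$ and $C_4$, and $\sigma$ swaps the factors. Hence for one third of all $y\in W\sigma$, the square $y^2$ normalizes no subgroup of type $B_4$.

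\emph{Types $E_6$, ${}^2E_6$, $E_7$, $E_8$.} Five cases remain. In each, $W_0$ is the stabilizer of a vector modulo $2$:
\[
\begin{array}{|l|l|l|}\hline
W&W/Z(W)&W_0\\ \hline
E_6&O^-(6,2)&D_5\text{ (singular)},\ A_5A_1\text{ (nonsingular)}\\
E_7&Sp(6,2)&D_6A_1\\
E_8&O^+(8,2)&D_8\text{ (singular)},\ E_7A_1\text{ (nonsingular)}\\ \hline
\end{array}
\]
Write $s_m=s_m(2)$. By \eqref{sm}, $s_0,\dots,s_3$ are $1,\frac13,\frac{19}{45},\frac{1189}{2835}$. Since $s_3>1/3$, this settles $E_7$.

Let $z_m^\pm$ be the proportion of elements of $O^\pm(2m,2)$ with no eigenvalue $1$, where $z_0^+=1$ and $z_0^-=0$. These elements lie in $SO$. So \S\ref{tori} gives $z_m^++z_m^-=s_m$ and
\[ \sum_m(z_m^+-z_m^-)t^m=\exp\Big(\sum_j\frac{t^j}{2j}\Big(\frac1{2^j+1}-\frac1{2^j-1}\Big)\Big)=\prod_{i\ge1}(1-t4^{-i}). \]
In particular $z_3^-$ and $z_4^+$ exceed $1/5$.

For $a=1,2,3$ the groups $O^\pm(2a,2)$ are $S_2,S_3$; $S_3\wr S_2,S_5$; $S_8,W(E_6)$. The single unipotent Jordan blocks are the elements of order $2^a$, and in each group their proportion is $2^{-a}$. So a proportion $2^{-a}s_{m-a}$ of $O^\pm(2m,2)$ has a single block of size $2a$ as generalized $1$-eigenspace. Apply Lemma \ref{block} with $m=3,4$. The proportion of derangements is at least $\frac15+\frac12s_{m-1}>.4$ on singular vectors, and at least $\frac15+\frac14s_{m-2}+\frac18s_{m-3}>.34$ on nonsingular vectors.
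\end{proof}

\begin{cor}\label{bounded}
For simple primitive groups of Lie type of bounded rank, $\delta(G)\ge1/3-o(1)$ as $q\to\infty$.
\end{cor}

\begin{proof}
Work in the simply connected group $X^F$. By Theorem \ref{FG}(1) we may take the stabilizer to be $Y^F$ with $Y$ of maximal rank. Then $|Y:Y^\circ|$ divides $|W|$.

For a proportion $1-o(1)$ of $g\in X^F$, the power $g^{|W|}$ is regular semisimple. This follows from Lemma \ref{model}, since almost all elements of each torus are regular and the power map has bounded fibres. If such a $g$ lies in $Y$, then $g^{|W|}$ lies in a maximal torus of $Y^\circ$. This torus is $C_X(g^{|W|})$, so it is $F$-stable and contains $g$.

The $F$-stable maximal tori of $Y^\circ$ have types in a coset $W_0x$ as in Proposition \ref{twothirds}, where $W_0$ is the Weyl group of $Y^\circ$. Now apply that proposition and Lemma \ref{model}.
\end{proof}

\section{Classical groups of large rank}\label{large}

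\subsection{A limiting distribution}

Fix $k$. For $g\in\Gamma$ let $V^\flat$ be the sum of the primary components belonging to irreducible polynomials of degree at most $k$. Let $g^\flat$ be the isometry class of the pair $(V^\flat,g|_{V^\flat})$. Every invariant $k$-space lies in $V^\flat$. We distinguish five families: linear, unitary, symplectic, and orthogonal in even and in odd dimension.

\begin{lemma}\label{limit}
For each family and each $q$ there is a distribution $\mu$ with the following property. For $g$ uniform in $\Gamma$ or in $S$, the law of $g^\flat$ tends to $\mu$ in total variation as $m\to\infty$, uniformly in $q$.

One obtains $\mu$ from \S\ref{tori} by taking the numbers of $j$-cycles to be independent Poisson variables of mean $1/j$. The signs, the $x_c$ and the isometry type of $V_0$ are then chosen independently and uniformly.
\end{lemma}

\begin{proof}
A cycle contributes to $V^\flat$ only if $x_c$ has degree at most $k$ over $\F$. For a $j$-cycle this has probability at most $2q^{2k}(q+1)/(q^j-1)$, even given $\theta(x_c)$. The expected number of $j$-cycles is at most $1/j$. So the probability that a cycle longer than $L$ contributes tends to $0$ as $L\to\infty$, uniformly in $m$ and $q$. The same holds in the Poisson model.

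Fix $L$ and let $m\to\infty$. The numbers of cycles of lengths $1,\dots,L$ tend to independent Poisson variables, and with probability tending to $1$ there is a longer cycle. Given such a cycle, the product of all signs and the value $\theta(s)$ are uniform, and independent of the data attached to the short cycles. So conditioning on them does not affect those data, and the type of $V_0$ is as claimed. Finally, the law of $u$ on $V^\flat$ depends only on $s^\flat$.
\end{proof}

Given an isometry class of $k$-spaces, let $\delta_\infty$ be the $\mu$-probability that no member of it is invariant. For large $m$ both $\Gamma$ and $S$ are transitive on the class, and their proportions of derangements tend to $\delta_\infty$ uniformly in $q$. Under $\mu$ the characteristic polynomial has the same law for orthogonal as for symplectic groups, apart from an extra factor $z-1$ in odd dimension.

\subsection{$GL(n,q)$}

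\begin{prop}\label{GL}
For linear groups on $1$-spaces, $\delta_\infty=\kappa_q^{q-1}$. On $k$-spaces, $\delta_\infty>1/3$ unless $k=1$ and $q\le4$.
\end{prop}

\begin{proof}
An element fixes a $k$-space if and only if its characteristic polynomial $\chi$ has a divisor of degree $k$. So the first claim follows from \S\ref{poly}.

For $D$ of degree $k$, let $\nu_D$ be the proportion of elements of $GL(k,q)$ with characteristic polynomial $D$. This is also the expected number of invariant $k$-spaces on which $g\in GL(n,q)$ has polynomial $D$. Hence $\Pr(D\mid\chi)\le\nu_D$, and $\sum\nu_D=1$. The events $D\mid\chi$ are increasing in the independent variables $m_\phi$. By Harris's inequality \cite{Hr},
\[ \delta_\infty\ge\prod_D(1-\nu_D). \]
Now $1-\nu\ge(5/6)^{6\nu}$ for $0\le\nu\le1/6$. So $\delta_\infty\ge(5/6)^6>1/3$ if every $\nu_D\le1/6$.

By \eqref{wts}, the $i$th copy of $\phi$ in $D$ contributes to $\nu_D$ a factor $Q^{i-1}/(Q^i-1)\le1/(Q-1)$. Thus $\nu_D\le(q-1)^{-k}$. For $q=2$, the copies of $z-1$ contribute $1$, $2/3$, and then at most $4/7<3^{-1/2}$ each. Any other irreducible factor, of degree $d$, contributes at most $3^{-d/2}$. So $\nu_D\le\frac23\,3^{-(k-2)/2}<1/6$ when $q=2$ and $k\ge5$.

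Five cases remain. For $(q,k)=(5,1)$ we have $\kappa_5^4>(.7603)^4>.334$. In the others, let $a_d$ be the number of irreducible factors of $\chi$ of degree $d$, counted with multiplicity. Each event below excludes a divisor of degree $k$, and its probability comes from \eqref{wts}.
\[
\begin{array}{|c|l|l|}\hline
(q,k)&\text{event}&\text{probability}\\ \hline
(3,2)&a_1\le1,\ a_2=0&2\kappa_3^2\kappa_9^3>.42\\
(2,2)&a_1\le1,\ a_2=0&2\kappa_2\kappa_4>.39\\
(2,3)&a_1\le2,\ a_1a_2=0,\ a_3=0&\kappa_2(1+\frac53\kappa_4)\kappa_8^2>.45\\
(2,4)&a_1,a_2\le1,\ a_1a_3=0,\ a_4=0&\frac43\kappa_2\kappa_4(1+\kappa_8^2)\kappa_{16}^3>.37\\ \hline
\end{array}
\]
\end{proof}

\subsection{Totally singular subspaces}

\begin{prop}\label{ts}
For unitary, symplectic and orthogonal groups on totally singular $k$-spaces, $\delta_\infty>1/3$.
\end{prop}

\begin{proof}
If such a space is invariant, then $DD^*\mid\chi$ for some $D$ of degree $k$. We bound the probability of this event, so the orthogonal case reduces to the symplectic one.

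Put $m'_\phi=\lfloor m_\phi/2\rfloor$ if $\phi=\phi^*$. For each pair $\phi\ne\phi^*$, put $m'=m$ for one member and $m'=0$ for the other. The event implies that $\prod\phi^{m'_\phi}$ has a divisor of degree $k$.

The $m'_\phi$ are independent. Apart from those set to $0$, they satisfy
\[ \frac{\Pr(m'_\phi=a+1)}{\Pr(m'_\phi=a)}\le\frac{Q^{-1}}{1-Q^{-a-1}}. \]
This is clear for the first two sequences in \eqref{wts}. For the third, say $(w_j)$, both $w_{2a+2}/w_{2a}$ and $w_{2a+3}/w_{2a+1}$ are at most the right side. Equality holds for the multiplicity of $\phi$ in the linear family over $\F$. Hence that multiplicity stochastically dominates $m'_\phi$, and Proposition \ref{GL} applies unless $k=1$ and $|\F|\le4$.

In those cases we compute the probability that $m'_\phi=0$ for all linear $\phi$. For symplectic groups with $q=2,3,4$ it is $c_2$, $c_3^2$, $c_4\kappa_4$. For unitary groups with $q=2$ it is $\big(\frac43\prod(1+(-2)^{-i})\big)^3$. All four numbers exceed $.39$.
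\end{proof}

\subsection{Nondegenerate subspaces}

From here on $Q$ denotes a quadratic form.

\begin{prop}\label{nd}
For any isometry class of nondegenerate $k$-spaces, or of nonsingular $1$-spaces, $\delta_\infty\ge1/3$.
\end{prop}

\begin{proof}
For $U$ in the class, write an element of its stabilizer in $\Gamma$ as $h=(A,B)$, acting on $U\perp U^\perp$. If $B$ fixes a subspace of $U^\perp$ isometric to $U$, then $\fix(h)\ge2$.

\emph{Case 1: $\Gamma$ unitary or symplectic, or orthogonal with $n$ odd and $k$ even.} Up to sign, $B$ is uniform in a smaller group of the same family. Lemmas \ref{fp}(1) and \ref{limit} give $\delta_\infty\ge(1-\delta_\infty)/2$, as required.

\emph{Case 2: $\Gamma$ orthogonal, $n$ even, $k$ odd.} This includes nonsingular $1$-spaces for $q$ even. An element with a fixed point has an eigenvalue $\pm1$. So $\delta_\infty\ge c_q^{\gcd(2,q-1)}>.39$.

\emph{Case 3: $\Gamma$ orthogonal, $n$ and $k$ even.} For half of the elements $h$, both $A$ and $B$ lie in $SO$, and we argue as in Case 1. For the other half neither does. We claim that at least $3/4$ of the latter have $\fix(h)\ge2$. Then $\delta_\infty\ge\frac14(1-\delta_\infty+\frac34)$, so $\delta_\infty\ge7/20$.

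Outside $SO$, both $A$ and $B$ have the eigenvalues $1$ and $-1$. Let $u\in U$ and $u'\in U^\perp$ be eigenvectors for the same eigenvalue $\pm1$. If both are singular, the isometry $x\mapsto x+(x,u)u'-(x,u')u$ commutes with $h$ and moves $U$. If $Q(au+u')\ne0$ for some $a\ne0$, so does the reflection in $au+u'$. Thus $\fix(h)=1$ forces $q\le3$ and $Q(u')=-Q(u)\ne0$, for all such $u,u'$.

Let $q=3$ and fix $A$. If $\fix(h)=1$, then $B$ sends some orthogonal pair $(v,v')$, with prescribed nonzero values of $Q$, to $(v,-v')$. Since $SO(U^\perp)$ is transitive on pairs with these values, the expected number of such pairs is $1$. They occur in fours $(\pm v,\pm v')$, so the probability that there is one is at most $1/4$.

Let $q=2$ and suppose that $\fix(h)=1$. The fixed spaces of $A$ and $B$ have odd dimension and contain no nonzero singular vector, so they are lines. By Lemma \ref{block}, the generalized $1$-eigenspaces are planes $P=\langle u,v\rangle$ and $\langle u',v'\rangle$. The planes $\langle u',v'\rangle$ and $\langle u',v'+u\rangle$ are invariant, nondegenerate and orthogonal to $U\cap P^\perp$. They have opposite types, because $Q(v'+u)=Q(v')+1$. Replacing the summand $P$ of $U$ by the one isometric to it gives a second fixed point. This contradiction proves the claim.

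\emph{Case 4: $\Gamma$ orthogonal, $n$ and $k$ odd.} Here $q$ is odd. Under $\mu$, the generalized eigenspaces $V_1$ and $V_{-1}$ and the remaining part $V'$ of $V^\flat$ are independent. The regular unipotent elements form a proportion $q^{-a}$ of $SO(2a+1,q)$. So, by \S\ref{poly}, with probability $c_q^2q^{-a}$ we have $V_{-1}=0$ and $V_1$ is a single Jordan block of size $2a+1$. Given this event, the type of $V_1$ is uniform and independent of $V'$.

On this event, a fixed point has the form $V_1\perp U'$ with $U'\le V'$ of dimension $2b=k-2a-1$. The required type of $U'$ is uniform and independent of $V'$. Let $p_a$ be the conditional probability of a fixed point. Then $p_a=0$ if $b<0$, and $p_a=1/2$ if $b=0$.

For $b>0$, the expected number of invariant $U'\le V'$ of type $\pm$ is at most the proportion of elements of $O^\pm(2b,q)$ with no eigenvalue $\pm1$. By \S\ref{tori} these two proportions have sum $s_b(q)$. Hence $p_a\le s_b(q)/2$.

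Now $\delta_\infty\ge c_q^2\sum_aq^{-a}(1-p_a)$. For $q\ge5$ this is at least $c_q^2q/(2q-2)>.36$. For $q=3$, \eqref{sm} shows that the $s_b(3)$ are the partial sums of an alternating series $1-\frac34+\frac{27}{160}-\cdots$ with decreasing terms. So $s_b(3)<1/2$ for $b\ge1$, and $p_a\le1/4$ for all but one $a$. Therefore $\delta_\infty\ge c_3^2(\frac34\cdot\frac32-\frac14)>.34$.
\end{proof}

\subsection{Quadratic forms}

\begin{prop}\label{forms}
Let $q$ be even, and let $Sp(2m,q)$ act on the quadratic forms of type $\epsilon$ polarizing to its form. If $q\ge4$, then $\delta\ge11/30-o(1)$ as $m\to\infty$, uniformly in $q$. If $q=2$, then $\delta$ tends to $\frac{c_2}2\sum_{d\ge0}2^{-d}/|GL(d,2)|$.
\end{prop}

\begin{proof}
Let $K(g)$ be the fixed space of $g$ on $V$. If $g$ fixes a form $Q$, then its fixed forms are the $Q+(v,\cdot)^2$ with $v\in K(g)$. The group has two orbits on forms and two on vectors. Comparing average numbers of fixed points shows that every element fixes a form (cf.\ \cite{I}).

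All forms fixed by $g$ have the type of $Q$ if and only if $Q$ vanishes on $K(g)$. Hence $\delta=\sum_dq^{-d}a_d$, where $a_d$ is the proportion of $h\in O^{-\epsilon}(2m,q)$ with $K(h)$ totally singular of dimension $d$. By Lemma \ref{limit}, $a_0=c_q/2+o(1)$. This gives the first claim.

Let $q=2$ and $d\ge1$, and write $r_v$ for the reflection in $v$. Consider the following two sets of pairs:
\begin{enumerate}
\item[(i)] $(h',v)$ with $K(h')$ totally singular of dimension $d$, $Q(v)=1$ and $v\notin K(h')^\perp$;
\item[(ii)] $(h,x+K)$ with $K=K(h)$ totally singular of dimension $d-1$, $x\in K^\perp$, $Q(x)=0$ and $Q(hx+x)=1$.
\end{enumerate}
Given (i), put $h=r_vh'$. Since $v\notin\im(h'-1)$, we have $K(h)=K(h')\cap v^\perp$. Also $hx=x+v$ for $x\in K(h')\setminus K(h)$. Given (ii), put $v=hx+x$ and $h'=r_vh$. Then $(x,v)=Q(v)=1$, so $K(h')=K+\langle x\rangle$. These constructions are inverse bijections.

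In (i), each $h'$ has $(\frac12+o(1))(1-2^{-d})2^{2m}$ partners. In (ii), consider the quadratic forms $Q(x)$, $Q(hx+x)$ and their sum. On $V$ their polar forms have radicals $0$, $\ker(h+1)^2$ and $\ker(h^2+h+1)$. The dimensions of these are bounded in probability. For $h\in SO$ this follows from Lemma \ref{limit}, and multiplication by a reflection changes them by at most $2$. So for all but $o(1)$ of the elements $h$, each of the three forms vanishes on a proportion $\frac12+o(1)$ of $K^\perp/K$. Such an $h$ has $(\frac14+o(1))2^{2m-2d+2}$ partners.

It follows that $2^{2d-1}(1-2^{-d})a_d=a_{d-1}+o(1)$. The coefficient is $|GL(d,2)|/|GL(d-1,2)|$. Thus $a_d\to c_2/(2|GL(d,2)|)$, and dominated convergence finishes the proof.
\end{proof}

\section{An explicit bound}\label{explicit}

Throughout this section $G$ is simple and primitive, with insoluble point stabilizer $H$.

\subsection{Alternating groups}

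\begin{prop}\label{alt}
If $G=A_n$, then $\delta(G)\ge1/20$.
\end{prop}

\begin{proof}
If $H$ is intransitive on the $n$ points, then $\delta\ge1/3$ by \cite[\S3]{FG3}. So let $H$ be transitive. If $n\le7$, then $|G:H|\le15$ and \cite{CC} applies.

For $n/2<\ell\le n-3$, a proportion $1/\ell$ of the elements of $G$ have an $\ell$-cycle. If $8\le n\le37$, we can take $\ell\in\{5,7,11,19\}$. These elements are then derangements, by Jordan's theorem on cycles of prime length.

Let $n\ge38$ and take $\ell$ odd. If $H$ is primitive, it contains no $\ell$-cycle \cite{J}. If it is imprimitive, it contains one only if the block size divides $\ell$. So among any four consecutive integers in $(n/2,n-3]$ there is an odd $\ell$ for which $H$ contains no $\ell$-cycle. An element commutes with each of its cycles. Lemma \ref{fp}(2) with $b=3$ gives $\delta\ge\frac23\cdot\frac{n-13}{8n}>\frac1{20}$.
\end{proof}

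\subsection{Subspace actions}

In this subsection we apply Lemma \ref{dixon} to the model of \S\ref{tori} for $S$. Given $\pi$, the signs and the values $\theta(x_c)$, the $x_c$ are independent and uniform on fibres of $\theta$. So it suffices that $\eta_j$ bound the proportion of discarded elements in each fibre. The conclusion then also holds given the product of the signs.

\begin{lemma}\label{points}
Let $G$ be an orthogonal group acting on nonsingular $1$-spaces, or a symplectic group with $q$ even acting on quadratic forms. If $m\ge3$, then $\delta(G)\ge1/16$. The same holds for $PSp(4,q)$ on the cosets of $PSL(2,q^2).2$.
\end{lemma}

\begin{proof}
Take $k=1$ and $K=2$, and discard $c$ if $x_c=\pm1$. We may take $\eta_j=4/(3^j-1)$ for $q$ odd and $\eta_j=1/(2^j-1)$ for $q$ even, so $\eta=1/4$ and $E=1$ are allowed. Thus, given the product of the signs, with probability at least $1/8$ there is no eigenvalue $\pm1$ outside $V_0$.

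For orthogonal groups of even dimension, such an element is a derangement. In the other cases it fixes only one nonsingular $1$-space or quadratic form, whose type is given by the product of the signs. This gives $1/16$.

The last action is the case $m=2$ of minus type. With probability $1/4$ there is a positive $2$-cycle $c$, and then $x_c\ne\pm1$ with probability at least $1/2$.
\end{proof}

Let $h_G$ be the Coxeter number of the algebraic group underlying $G$.

\begin{lemma}\label{sub}
Let $G$ be classical with $h_G\ge14$, and let $H$ be reducible. Then $\delta(G)\ge1/20$, unless possibly $G$ is not linear and $H$ fixes a totally singular space of dimension $\lfloor n/2\rfloor$.
\end{lemma}

\begin{proof}
Call a polynomial symmetric if $D=D^*$; for linear groups, call every polynomial symmetric. By Lemma \ref{points} we may exclude nonsingular $1$-spaces in orthogonal groups. Then there is $t\le n/2$ such that the polynomial $\chi$ of any element with a fixed point has a symmetric divisor of degree $t$. Here $t\ge1$, and $t\ge2$ for $Sp$ and $SO$. Put $k=t$ for $GL$ and $U$, and $k=\lfloor t/2\rfloor$ otherwise. Thus $1\le k\le m/2$.

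Discard $c$ if $s$ has a repeated eigenvalue on $V_c$. Each cycle that is kept gives a minimal symmetric factor of $\chi$ of degree greater than $t$. If fewer than $k$ points are discarded, the rest of $\chi$ has degree less than $t$, and the element is a derangement. Put $i=\lfloor j/2\rfloor$.

For $GL$ and $U$ we have $m\ge14$; take $K=\max(k,7)$. A discarded $x_c$ lies in the cyclic group attached to a proper divisor of $j$. There are at most $2q^i-1$ such elements, and $q^4-1$ when $j=8$. The fibres have size at least $(q^j-1)/(q+1)$. So we may take $\eta_8=3/17$ and $\eta_j=6\cdot2^{-\lceil j/2\rceil}$ for $j\ge9$. With $\eta=3/16$ and $E=1$, Lemma \ref{dixon} gives $\delta\ge13/256$.

For $Sp$ and $SO$ we have $m\ge7$; take $K=\max(k,4)$. A discarded $x=x_c$ satisfies $x^{q^d}=x^{\pm1}$ for some $1\le d\le i$. There are at most $4(q^i-1)$ such elements. The fibres have size at least $(q^j-1)/\gcd(2,q-1)$. So we may take $\eta_j=4/(2^{\lceil j/2\rceil}+1)$. With $\eta=4/9$ and $E=2$ we get $\delta\ge5/99$.
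\end{proof}

\subsection{Primitive prime divisors}\label{ppd}

Let $G$ be classical of characteristic $p$, and let $\hat H\le S$ be the preimage of $H$. Call $e\ge3$ \emph{admissible} if $n/2<e\le n$, where $e$ is odd for $U$, even for $Sp$ and $SO$, and less than $n$ for $SO^+$.

Let $\Phi_e^*(q)$ be the largest divisor of $q^e-1$ coprime to $q^i-1$ for all $0<i<e$. Put $R_e=\Phi^*_{2e}(q)$ for unitary groups, and $R_e=\Phi_e^*(q)$ otherwise. Every prime divisor of $R_e$ exceeds $e$. By \cite[Lemma 2.1]{GM1}, $R_e>1$ for $e\ge7$. Moreover $R_e>2e+1$ if $q\ge7$, and also if $e\ge13$ and $e\ne18,20$.

Say that $H$ \emph{misses} $e$ if $\hat H$ has no element of order $R_e$. If $H$ misses the admissible values $e_1<\dots<e_r$, then
\begin{equation}\label{miss}
\delta(G)\ge\frac{e_1}{e_1+1}\sum_{i}\frac1{e_i+1}>\frac1{e_1+2}.
\end{equation}
Indeed, with probability at least $1/e$ there is an $e$-cycle $c$, or a negative $(e/2)$-cycle for $Sp$ and $SO$. Then $x_c$ has order not coprime to $R_e$ with probability $1-1/R_e\ge e/(e+1)$. The resulting element is irreducible on $V_c$, so these events are disjoint for different $e$. It centralizes the subgroup of order $R_e$ of $A_c$, whose orbits all have length greater than $e$. So Lemma \ref{fp}(2) applies.

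We use \cite[Theorem 2.2]{GM1}. Suppose that $\hat H$ is irreducible and does not miss some admissible $e$ with $R_e>2e+1$. Then one of the following holds:
\begin{enumerate}
\item[(a)] $\hat H$ contains $SU(V)$, $Sp(V)$ or $\Omega(V)$;
\item[(b)] $\hat H$ normalizes a field $\mathbb E\subseteq\operatorname{End}(V)$ of prime degree $b$ over $\F$;
\item[(c)] $n\le9$, and $H$ is almost simple of Lie type in characteristic $p$.
\end{enumerate}
(The subfield case there cannot occur: if $|\F|=p^a$, then $R_e$ is divisible by the primitive prime divisors of $p^{ae}-1$, and these exist in all our applications.)

In case (b) we have $b\le n/2$, since $H$ is insoluble. So $C_{\hat H}(\mathbb E)$ contains every element of $\hat H$ of order $R_e$, for each admissible $e$, and it is irreducible by Clifford's theorem. Its commuting algebra is therefore a field. Hence $\mathbb E$ is stable under taking adjoints, and any form preserved by $S$ comes from a bilinear or Hermitian form over $\mathbb E$. Thus $H$ is an extension field subgroup.

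\begin{prop}\label{bigclass}
If $G$ is classical and $h_G\ge14$, then $\delta(G)\ge1/20$.
\end{prop}

\begin{proof}
Here $n\ge14$. We claim that, outside the cases settled by Lemmas \ref{points} and \ref{sub}, one of the following holds:
\begin{enumerate}
\item[(I)] $H$ misses at least one of any two consecutive admissible values;
\item[(II)] $H$ misses every admissible $e$ with $R_e>2e+1$.
\end{enumerate}
An element of order $R_e$ has exactly one nontrivial constituent on $V$, of dimension $e$. So the stabilizer of a totally singular $\lfloor n/2\rfloor$-space misses every admissible $e$.

If $\hat H$ is irreducible and (II) fails, then (a) or (b) holds. Recall that an irreducible isometry in dimension greater than $1$ requires even dimension for a bilinear form, and odd dimension for a Hermitian form. In case (a), $G$ is linear and $H$ is the stabilizer of a form up to scalars. So the values not missed all have the same parity. In case (b), they are all divisible by $b$. This gives (I) unless $b=2$ and $G$ is symplectic or orthogonal. In that case the form over $\mathbb E$ determines the parity of $e/2$, and again (I) holds.

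In case (I), $H$ misses at least $\lfloor(n-4)/8\rfloor$ admissible values $e\le n-2$. If $n\le20$, then \eqref{miss} gives $\delta>1/n$. If $n\ge21$, it gives $\delta\ge\frac{11}{12}\cdot\frac{n-11}{8(n-1)}>\frac1{20}$.

In case (II) with $n\le25$, $H$ misses $13$ or $14$, so $\delta>1/16$. If $n\ge26$, it misses at least $(n-15)/4\ge(n-11)/8$ admissible values $e\le n-2$, and the previous estimate applies.
\end{proof}

\subsection{$E_7(q)$ and $E_8(q)$}

Each cyclic torus $T$ used below is the centralizer of its elements of some prime order $r>\omega=|N_G(T):T|$. So the elements of order divisible by $r$ lie in conjugates of $T$, and they form a proportion at least $(1-1/r)/\omega\ge1/(\omega+1)$ of $G$. We write $\Phi_d$ for the value of the $d$th cyclotomic polynomial at $q$.

\begin{prop}\label{E78}
If $G=E_7(q)$ or $E_8(q)$, then $\delta(G)\ge1/19$.
\end{prop}

\begin{proof}
We use \cite[Proposition 2.11]{GM1} and \cite[\S4]{GM2}. In $E_8(q)$, each of the tori of orders $\Phi_{30}$ and $\Phi_{15}$ has $\omega=30$ and lies in only one maximal subgroup, its soluble normalizer. All prime divisors of these orders are at least $31$. So Lemma \ref{fp}(2) gives $\delta\ge\frac{30}{31}\cdot\frac2{31}$.

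In $E_7(q)$, the tori of orders $\Phi_2\Phi_{18}/\gcd(2,q-1)$ and $\Phi_1\Phi_9/\gcd(2,q-1)$ have $\omega=18$. Take for $r$ primitive prime divisors of $q^{18}-1$ and $q^9-1$ respectively. If $H$ contains a conjugate of neither torus, then $\delta\ge\frac12\cdot\frac2{19}$. The only maximal overgroup of the first torus has type ${}^2E_6(q)$. Those of the second are parabolic subgroups of type $E_6$ and the normalizer of their Levi subgroup. In each case the order is prime to the prime $r$ of the other torus, so $\delta\ge1/19$.
\end{proof}

\subsection{Small Coxeter number}

We need three more results about a simple group $G$ of Lie type over $\F_q$, of characteristic $p$. We take $G$ to be neither alternating nor ${}^2F_4(2)'$.

\begin{enumerate}
\item[(A)] \cite[Theorem 5.1]{IKS} Let $r\ne p$ be a prime dividing $|G|$. The proportion of elements of order divisible by $r$ is at least $(1-1/r)/h_G$, apart from some cases with $r=3$ and $G=PSL(3,q)$ or $PSU(3,q)$, where it is at least $1/9$.
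\item[(B)] \cite{GL} The proportion of elements of order divisible by $p$ exceeds $2/(5q)$.
\item[(C)] \cite[Corollary 5]{LPS} Suppose that the order of the maximal subgroup $H$ is divisible by every prime dividing $|G|$. Then, up to automorphisms, either the action is one of those in Lemma \ref{points}, or $(G,H)$ is in Table 1.
\end{enumerate}

In each row of Table 1, $H$ has no element of order $t$. The last column is the proportion of such elements in $G$. It is read from the centralizer orders in \cite{At}, or from a cyclic maximal torus when $t=25,63,65$.

\medskip
\centerline{{\sc Table 1}}
\[
\begin{array}{|l|l|c|c|}\hline
G&H&t&\text{proportion}\\ \hline
PSL(6,2)&2^5{:}PSL(5,2)&63&2/21\\
PSU(3,3)&PSL(2,7)&8&1/4\\
PSU(3,5)&A_7&8&1/4\\
PSU(4,2)&2^4{:}A_5,\ S_6&9&2/9\\
PSU(4,3)&PSL(3,4),\ A_7&8&1/8\\
PSU(5,2)&PSL(2,11)&15&2/15\\
PSU(6,2)&M_{22}&15&1/15\\
PSp(4,7)&A_7&25&1/5\\
Sp(4,8)&{}^2B_2(8)&65&12/65\\
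Sp(6,2)&S_8&9&1/9\\
\Omega^+(8,2)&2^6{:}A_8&9&1/9\\
\Omega^+(8,2)&A_9&8&1/16\\
G_2(3)&PSL(2,13)&8&1/4\\ \hline
\end{array}
\]

\begin{prop}\label{small}
If $G$ is of Lie type with $h_G\le13$, or $G={}^2F_4(2)'$, then $\delta(G)\ge1/20$.
\end{prop}

\begin{proof}
A quarter of the elements of ${}^2F_4(2)'$ have order $16$. None of them lies in an insoluble maximal subgroup, these being $PSL(3,3){:}2$, $PSL(2,25)$ and $A_6.2^2$ \cite{At}. By Proposition \ref{alt} we may now use (A)--(C).

By (C), Table 1 and Lemma \ref{points}, we may assume that some prime $r$ divides $|G|$ but not $|H|$. It is odd, since $H$ is insoluble. If $r\ne p$, then (A) gives $\delta\ge2/39$. If $r=p$ and $q\le7$, then (B) suffices. So assume that $q\ge9$ is odd and $p\nmid|H|$.

If $G=PSL(2,q)$, then $H=A_5$ and $q\ge11$. The elements of orders $1,2,3,5$ form a proportion at most $1/|G|+7/(q-1)<3/4$.

If $G$ is any other classical group, choose an admissible $e$. Then $e\le14$ and $R_e>2e+1$. Insoluble maximal subgroups that are reducible, or are as in (a), (b) or (c) of \S\ref{ppd}, have order divisible by $p$. So $H$ misses $e$, and $\delta>1/16$ by \eqref{miss}.

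Finally let $G$ be exceptional. By \cite[Proposition 2.11]{GM1} there is a cyclic torus $T$ of odd order, with $\omega\le12$, each of whose maximal overgroups is soluble or has order divisible by $p$. So $T$ has no fixed point. Lemma \ref{fp}(2) gives $\delta\ge\frac23\cdot\frac1{13}$.
\end{proof}

\section{Proofs of the theorems}\label{proofs}

Every transitive action maps onto a primitive one, and a derangement of the latter is a derangement of the former. So for lower bounds it suffices to consider primitive actions.

\begin{proof}[Proof of Theorem \ref{four}]
The four limits are given by Lemma \ref{limit} and Propositions \ref{GL} and \ref{forms}. Suppose that infinitely many groups outside these families have $\delta\le1/3-\varepsilon$. By Theorem \ref{BFthm} and Corollary \ref{bounded}, we may assume that they are classical, with dimension tending to infinity.

By Theorem \ref{FG}(2) and Proposition \ref{forms}, almost all of the actions are on totally singular, nondegenerate or nonsingular $k$-spaces. Using duality we take $k\le n/2$. By Theorem \ref{FG}(3), $k$ is bounded, so we may assume that it is constant. Lemma \ref{limit} and Propositions \ref{GL}, \ref{ts} and \ref{nd} now give $\delta\ge1/3-o(1)$, a contradiction.
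\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The first assertion follows from Theorem \ref{four}. For $SL(n,2)$ on $1$-spaces we have \cite{NP}
\[ \delta=\sum_{j=0}^n\frac{(-1)^j}{(2-1)(2^2-1)\cdots(2^j-1)}. \]
This is a partial sum of an alternating series for $\kappa_2$, and it is less than $\kappa_2$ for every odd $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Theorem \ref{BFthm} covers sporadic groups and soluble stabilizers. Propositions \ref{alt}, \ref{bigclass}, \ref{E78} and \ref{small} cover all other cases.
\end{proof}

\end{document}
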